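\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Next-order asymptotics of Fekete points and $\beta$-ensembles\\ in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the logarithm of the maximal Vandermonde determinant of $N$ points has an asymptotic term of order $N$ in every dimension, and that the same holds for the free energy of the associated $\beta$-ensembles. The results cover big line bundles with arbitrary smooth metrics, Laplace eigenfunctions on closed manifolds, and polynomials on the sphere, ball, simplex and cube.
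\end{abstract}

\section{Introduction}

Interpolation from an $N$-dimensional space of functions requires $N$ nodes with nonzero Vandermonde determinant. A classical choice, going back to Fekete \cite{Fek}, is to make this determinant as large as possible. Its positive powers also define natural random point sets, the $\beta$-ensembles. In this paper we find the asymptotics of the maximum, and of the partition functions of these ensembles, up to a factor $e^{o(N)}$. This is the precision at which the microscopic arrangement of the points first matters.

In one complex variable the determinant is a product over pairs of points, so the problem belongs to electrostatics. For the logarithmic energy on the two-sphere, a term of order $N$ was conjectured by Rakhmanov, Saff and Zhou \cite{RSZ}. Its existence was proved by B\'etermin and Sandier \cite{BS}, following the work of Sandier and Serfaty \cite{SS} in the plane. The value of its coefficient, predicted in \cite{BHS}, is obtained in the recent preprint \cite{OAI}. For $\beta$-ensembles the corresponding term is due to Lebl\'e and Serfaty \cite{LS}; see also \cite{BBNY}.

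In several variables there is no product formula. The leading term, and the equidistribution of Fekete points, were obtained by Berman, Boucksom and Witt Nystr\"om \cite{BB,BBW}, and the macroscopic large deviations of $\beta$-ensembles by Berman \cite{BerLDP}. Rates of equidistribution followed in \cite{LO,DMN,CMMO,DN}. On real spheres, Fekete points are known as extremal systems; they were computed by Sloan and Womersley \cite{SW} and shown to be equidistributed by Marzo and Ortega-Cerd\`a \cite{MO}. In these settings elementary inequalities locate the maximum within a factor $e^{O(N)}$, see \eqref{eq:window}. As far as we know, the existence of the coefficient of $N$ has been open in every dimension above one, except at the exactly solvable value of $\beta$. It is our main result, Theorem~\ref{thm:complex}, with real counterparts in Theorems~\ref{thm:riem} and~\ref{thm:domains}. We do not compute the constants in higher dimensions, and we give no rate of convergence.

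Our approach comes from the paper of Anderson, Reznikov, Vlasiuk and White \cite{ARVW} on covering and polarization, which builds on \cite{HSV}. There, asymptotics on a general set are deduced from asymptotics on cubes by two properties. The functional is \emph{short-range}, so separated pieces can be optimized independently. It is also \emph{stable}, so a small part that was left out can be repaired by adding a small proportion of points.

A determinant does not obviously have the first property, since weak interactions between distant pieces can make a matrix singular. We show that it becomes short-range once the number of points is left free. Adding $\ep$ to the diagonal of the Gram matrix makes distant pieces almost independent, and it amounts to deleting a small proportion of the points. Stability then restores the missing points at negligible cost. No electrostatics is used, and no regularity of the equilibrium measure is needed.

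Several ingredients are standard. The subadditive construction of the pressure is as in \cite{Rue}. Logarithms of determinants were studied as Hamiltonians in \cite{GY}. Identity \eqref{eq:trace} underlies the sampling algorithm of \cite{HKPV}. The local limit of the Bergman kernel is a form of Berman's bulk universality \cite{BerU}.

\section{Preliminaries}

Let $M$ be a compact space with a probability measure $\nu$. Let $H\subset L^2(\nu)$ be an $N$-dimensional space of continuous functions, or of continuous sections of a Hermitian line bundle. We regard sections as functions by means of a Borel frame of unit length. For an orthonormal basis $s_1,\dots,s_N$ of $H$, put
\[
K(x,y)=\sum_i s_i(x)\overline{s_i(y)},\qquad B(x)=K(x,x),\qquad v_x=N^{-1/2}K(\cdot,x)\in H .
\]
For a finite multiset $\omega=\{x_1,\dots,x_m\}$, the Gram matrix of the vectors $v_{x_i}$ and its determinant are
\[
G(\omega)=\big[K(x_i,x_j)/N\big]_{i,j},\qquad D(\omega)=\det G(\omega),\qquad D(\emptyset)=1 .
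\]
The number $D(\omega)$ does not depend on the basis or the frame. It vanishes for $m>N$, and for $m=N$ it equals $N^{-N}|\det s_i(x_j)|^2$. We study
\[
W(\beta)=\|D\|_{L^\beta(M^N,\,\nu^{\otimes N})},\qquad 0<\beta\le\infty .
\]
The $N$-point configurations attaining $W(\infty)$ are the \emph{Fekete configurations}. For $\beta<\infty$, the probability measure $W(\beta)^{-\beta}D^\beta\,\nu^{\otimes N}$ is the \emph{$\beta$-ensemble}. The value $\beta=1$ gives the determinantal process with intensity $B\nu$, and $W(1)=N!/N^N$.

We use two standard facts about Gram determinants:
\begin{align}
D(\omega\cup\{x\})&=D(\omega)\,\dist\big(v_x,\operatorname{span}\{v_y:y\in\omega\}\big)^2, \label{eq:step}\\
D(\omega\cup\omega')&\le D(\omega)D(\omega'). \label{eq:fischer}
\end{align}
The second is Fischer's inequality. In particular,
\begin{equation}\label{eq:window}
e^{-N}\le W(1)\le W(\infty)\le (\max B/N)^N .
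\end{equation}

\section{Notation}

We consider sequences of spaces $H_k$ of dimension $N=N_k\to\infty$, and attach the index $k$ to the objects defined above. The cardinality of $\omega$ is $|\omega|$, and the Lebesgue measure of a set $E$ is $|E|$. We put $1/\beta=0$ for $\beta=\infty$. A Borel set is \emph{Jordan measurable} if its boundary has measure zero. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The trace norm and the Hilbert--Schmidt norm of an operator are $\|\cdot\|_1$ and $\|\cdot\|_2$.

\section{Main results on complex manifolds}

Let $M$ be a connected projective manifold of complex dimension $n$, and let $\nu$ be a smooth positive volume form of total mass one. Let $L$ be a big line bundle, for instance an ample one. Fix any smooth Hermitian metric $h=e^{-\phi}$ on $L$, with curvature form $\Theta=dd^c\phi$. We take $H_k=H^0(M,L^k)$, with the norm given by $h^k$ and $\nu$.

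Let $\phi_e$ be the upper envelope of the plurisubharmonic weights on $L$ lying below $\phi$. Let $S$ be the set where $\phi_e=\phi$ and $\Theta>0$. The Bergman function is known to behave as follows.

\begin{known}[Berman \cite{Ber}]\label{thm:berman}
The number $V=\int_S\Theta^n/n!$ is positive, and $k^{-n}B_k$ converges almost everywhere to the density of $\mathbf 1_S\,\Theta^n/n!$ with respect to $\nu$.
\end{known}

The \emph{equilibrium measure} is $\mu=V^{-1}\mathbf 1_S\,\Theta^n/n!$. We write $\mu=\rho\,\nu$. Our first theorem says that the geometry enters the term of order $N$ only through the entropy of $\mu$.

\begin{theorem}\label{thm:complex}
For every $n\ge1$ and $0<\beta\le\infty$ there is a finite constant $f_n(\beta)$, depending only on $n$ and $\beta$, such that for all $M,\nu,L,h$ as above
\[
\lim_{k\to\infty}\frac1N\log W_k(\beta)=f_n(\beta)+\Big(1-\frac1\beta\Big)\int_M\log\rho\,d\mu .
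\]
\end{theorem}

Put $c_n=f_n(\infty)$. For an arbitrary basis $s_1,\dots,s_N$ of $H_k$, the case $\beta=\infty$ reads
\[
\frac{\max|\det s_i(x_j)|^2}{\int|\det s_i(x_j)|^2\,d\nu^{\otimes N}}
=\exp\Big(N\Big(1+c_n+\int\log\rho\,d\mu\Big)+o(N)\Big).
\]
For projective space with the Fubini--Study metric and volume we have $\rho=1$, and the functions $\sqrt{N\,k!/\alpha!}\,z^\alpha$ form an orthonormal basis. This gives a statement about the classical Vandermonde determinant.

\begin{corollary}
Let $N=\binom{k+n}{n}$, and let $\alpha$ run over the multi-indices of length $n+1$ with $|\alpha|=k$. Taking the maximum over unit vectors $z_1,\dots,z_N\in\C^{n+1}$, we have
\[
\max\,\log|\det(z_j^\alpha)|^2=-\sum_{|\alpha|=k}\log\frac{k!}{\alpha!}+c_nN+o(N).
\]
\end{corollary}

\begin{remark}
We have $-1\le c_n<0$. The first inequality follows from \eqref{eq:window}. For the second, cut projective space into at most $N/2$ sets of diameter $O(k^{-1/2})$. Any $N$ points then contain at least $N/4$ disjoint pairs, each pair lying in one set. For such a pair $D_k=1-|\langle z,z'\rangle|^{2k}\le 1-a_n$ with $a_n>0$, and \eqref{eq:fischer} applies.

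For $n=1$, Stirling's formula gives $c_1=-C_{\log}-\frac12\log\frac\pi2$, where $C_{\log}$ is the coefficient of $N$ in the minimal logarithmic energy of the two-sphere. The value of $C_{\log}$ in \cite{BHS,OAI} corresponds to $c_1\approx-0.170$.
\end{remark}

Call a sequence of $N$-point configurations $\omega_k$ \emph{asymptotically maximal} if $D_k(\omega_k)\ge e^{-o(N)}W_k(\infty)$. Such configurations are equidistributed by \cite{BBW}. We show that the determinant itself is distributed over $M$ in a definite way.

\begin{theorem}\label{thm:distr}
If $\omega_k$ is asymptotically maximal and $U\subset M$ is Jordan measurable, then
\[
\frac{|\omega_k\cap U|}{N}\to\mu(U),\qquad
\frac1N\log D_k(\omega_k\cap U)\to\int_U(c_n+\log\rho)\,d\mu .
\]
\end{theorem}

\section{Linear statistics}

In this section $\Theta>0$ everywhere, so that $S=M$. In this case Theorem~\ref{thm:berman} has a uniform refinement.

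\begin{known}[{see \cite[Theorem 4.1.1]{MM}}]\label{thm:tyz}
For a positively curved metric, $B_k\nu=k^n\Theta^n/n!+O(k^{n-1})\nu$. The error is uniform when $h$ ranges over a $C^\infty$-compact set of positively curved metrics.
\end{known}

Lev and Ortega-Cerd\`a \cite{LO} proved that the empirical measure of a Fekete configuration is at Wasserstein distance of exact order $k^{-1/2}$ from $\mu$. For $\beta$-ensembles, an upper bound of this order is given in \cite{CMMO}. The next theorem describes smooth statistics exactly at this scale. For a nonconstant smooth real function $u$, put
\[
Y_k(\omega)=\sqrt k\,\Big(\frac1N\sum_{x\in\omega}u(x)-\int u\,d\mu\Big),\qquad
\sigma^2=-\frac1V\int_M u\,dd^cu\wedge\frac{\Theta^{n-1}}{(n-1)!}>0 .
\]

\begin{theorem}\label{thm:fluct}
If $\omega_k$ is asymptotically maximal, then $Y_k(\omega_k)\to0$. For the $\beta$-ensemble with $0<\beta<\infty$, and every real $s$,
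\[
\lim_{k\to\infty}\frac1N\log\mathbb E\,e^{sNY_k}=\frac{\sigma^2s^2}{2\beta}.
\]
\end{theorem}

By the G\"artner--Ellis theorem, $Y_k$ therefore satisfies a large deviation principle with speed $N$ and the Gaussian rate function $\beta y^2/(2\sigma^2)$.

\section{Main results on real manifolds and domains}

Let $M$ be a closed connected Riemannian manifold of dimension $d$, scaled to have volume one, and let $\nu$ be its volume measure. Let $H_\lambda$ be spanned by the Laplace eigenfunctions with eigenvalue at most $\lambda^2$. On a round sphere these are the spaces of polynomials of bounded degree.

\begin{known}[H\"ormander \cite{Hor}]\label{thm:horm}
As $\lambda\to\infty$, uniformly in $x$ and locally uniformly in $u,v\in T_xM$,
\[
\lambda^{-d}K_\lambda\big(\exp_x(u/\lambda),\exp_x(v/\lambda)\big)\to(2\pi)^{-d}\int_{|\xi|\le1}e^{i\langle u-v,\xi\rangle}d\xi .
\]
On compact sets disjoint from the diagonal, $K_\lambda=O(\lambda^{d-1})$.
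\end{known}

\begin{theorem}\label{thm:riem}
For every $d\ge1$ and $0<\beta\le\infty$ there is a finite constant $g_d(\beta)$ such that, for every $M$ as above,
\[
\lim_{\lambda\to\infty}\frac1N\log W_\lambda(\beta)=g_d(\beta).
\]
In particular, for extremal systems on the $d$-sphere, $D^{1/N}$ converges to $e^{g_d(\infty)}$.
\end{theorem}

Finally, let $H_k$ consist of the polynomials of total degree at most $k$ on a standard domain in $\R^d$. We take the probability measure $\nu$ with density proportional to
\begin{itemize}
\item $(1-|x|^2)^{-1/2}$ on the unit ball;
\item $(x_0x_1\cdots x_d)^{-1/2}$ on the simplex, in barycentric coordinates;
\item $\prod_i(1-x_i^2)^{-1/2}$ on the cube $[-1,1]^d$.
\end{itemize}
The Fekete configurations themselves do not depend on $\nu$.

\begin{theorem}\label{thm:domains}
For $0<\beta\le\infty$, the limit of $N^{-1}\log W_k(\beta)$ exists and is finite for the ball, the simplex and the cube. For the ball and the simplex it equals $g_d(\beta)$.
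\end{theorem}

\section{Proofs}

\subsection{Asymptotics for admissible sequences}\label{sec:general}

We derive all the results from one statement about reproducing kernels.

\begin{defin}
A \emph{model kernel} is a continuous positive semidefinite kernel $\K$ on $\R^d$ such that
\[
\K(u,u)=1,\qquad 1-|\K(u,v)|\le C|u-v|^2,\qquad\int_{\R^d}|\K(0,v)|^2dv=1,
\]
and whose determinants $\D(u_1,\dots,u_m)=\det[\K(u_i,u_j)]$ are invariant under a common translation of the points.
\end{defin}

We shall use the Fock kernel on $\C^n=\R^{2n}$, and the Paley--Wiener kernel of a convex body $\Omega\subset\R^d$ of volume one:
\[
\K_{\rm F}(u,v)=e^{\pi u\cdot\bar v-\pi|u|^2/2-\pi|v|^2/2},\qquad
\K_\Omega(u,v)=\int_\Omega e^{2\pi i\langle u-v,\xi\rangle}d\xi .
\]

Let $X\subset\R^d$ be a bounded Jordan-measurable set with $|X|=1$, equipped with Lebesgue measure. Let $H_k\subset L^2(X)$ be spaces of bounded Borel functions, of dimension $N\to\infty$, and put $\ell=N^{-1/d}$. The definitions of Section~2 apply, with suprema in place of maxima.

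\begin{defin}
The sequence $H_k$ is \emph{admissible}, with model kernel $\K$ and density $\rho\ge0$, if the following conditions hold.
\begin{itemize}
\item[(H1)] There is $C_0\ge1$ such that, for all $k$ and all $x,y\in X$,
\[
\|v_x\|^2\le C_0,\qquad\min_{t\in\R}\|v_x-e^{it}v_y\|\le C_0|x-y|/\ell .
\]
\item[(H2)] For each $x$ with $\rho(x)>0$ there is a linear map $A_x$ of $\R^d$ with $|\det A_x|=\rho(x)$, such that for all $m\geq1$ and $u_1,\dots,u_m\in\R^d$
\[
D_k(x+\ell u_1,\dots,x+\ell u_m)\to\rho(x)^m\,\D(A_xu_1,\dots,A_xu_m)
\]
in measure, as functions of $x\in X$. The right-hand side is read as $0$ when $\rho(x)=0$.
\end{itemize}
\end{defin}

The case $m=1$ shows that $\rho\le C_0$ almost everywhere and $\int\rho=1$.

\begin{theorem}\label{thm:general}
For an admissible sequence and $0<\beta\le\infty$,
\[
\lim_{k\to\infty}\frac1N\log W_k(\beta)=f_\K(\beta)+\Big(1-\frac1\beta\Big)\int_X\rho\log\rho\,d x,
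\]
where $f_\K(\beta)$ is finite and depends only on $\K$ and $\beta$.
\end{theorem}

By (H1), the left-hand side in (H2) is Lipschitz in $u_1,\dots,u_m$, uniformly in $k$. A diagonal argument shows that every subsequence has a further subsequence along which almost every $x$ is \emph{regular}. By this we mean that $x$ is an interior point of $X$ and the convergence in (H2) holds at $x$, locally uniformly in the $u_i$, for every $m$. The limits claimed below do not depend on the subsequence. We therefore assume that almost every point is regular.

Fix $\beta$. We now leave the number of points free. For a Borel set $E\subset X$ and $z>0$, define
\[
\Xi_k(E,z)=\Big(\sum_{m\ge0}\frac{N^m}{m!}\int_{E^m}\big(z^mD_k\big)^\beta\Big)^{1/\beta}\quad(\beta<\infty),\qquad
\Xi_k(E,z)=\sup_{\omega\subset E}z^{|\omega|}D_k(\omega)\quad(\beta=\infty).
\]
For bounded $E\subset\R^d$, define $\Xi(E,z)$ in the same way, with $\D$ in place of $D_k$ and $1$ in place of $N^m$. Following the scheme of \cite{ARVW}, we isolate four properties of these functionals. They are verified in Section~\ref{sec:verify}.

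\begin{itemize}
\item \underline{Monotonicity and subadditivity}. The quantity $\log\Xi_k(E,z)$ is nonnegative, nondecreasing in $E$ and $z$, and subadditive in $E$. It is at most $C(z)$ if $E$ lies in a cube of side $\ell$.

\item \underline{Asymptotics on cubes}. There is a finite function $p(z)\ge0$, convex in $\log z$ and depending only on $\K$ and $\beta$, with the following property. Put
\[
P(x,z)=\rho(x)\,p\big(z\rho(x)^{1-1/\beta}\big),
\]
and $P(x,z)=0$ if $\rho(x)=0$. For regular $x$ and cubes $Q$ with sides parallel to the axes,
\begin{equation}\label{eq:cubes}
\lim_{|Q|\to\infty}\ \lim_{k\to\infty}\frac{\log\Xi_k(x+\ell Q,z)}{|Q|}=P(x,z).
\end{equation}

\item \underline{Short-range property}. For all $z,\gamma>0$ there is $\eta>0$, independent of $k$, with the following property. Let $E_j\subset Q_j\subset X$ be finitely many Borel sets, with the $Q_j$ disjoint. Suppose that $\int_{X\setminus Q_j}|v_x|^2\le\eta$ for all $j$ and all $x\in E_j$. Then
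\begin{equation}\label{eq:short}
\sum_j\log\Xi_k(E_j,e^{-\gamma}z)\le\log\Xi_k(X,z)+\gamma N .
\end{equation}

\item \underline{Stability}. There is a function $\delta(z)$, tending to $0$ as $z\to\infty$, such that for all $k$
\begin{equation}\label{eq:stab}
0\le\log\Xi_k(X,z)-N\log z-\log W_k(\beta)-\frac1\beta\log\frac{N^N}{N!}\le\delta(z)N .
\end{equation}
\end{itemize}

The first two properties imply that $P(\cdot,z)$ is bounded outside a null set. The first three give the asymptotics of $\Xi_k$.

\begin{lemma}\label{lem:grand}
For every $z>0$ and every Jordan-measurable $U\subset X$,
\begin{equation}\label{eq:upper}
\limsup_{k\to\infty}\frac1N\log\Xi_k(U,z)\le\int_UP(x,z)\,dx .
\end{equation}
For $U=X$ the limit exists and equality holds.
\end{lemma}

\begin{proof}
Let $R$ be a large integer and $Q_R=[0,R)^d$. For each $t\in\ell Q_R$, the cubes $y+\ell Q_R$ with $y\in t+\ell R\,\mathbb Z^d$ tile $\R^d$. For integrable $F$, the average over $t$ of $\sum_yF(y)$ equals $NR^{-d}\int F$.

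\smallskip\noindent\textbf{Upper bound.} Since $|\partial U|=0$, the tiles that meet $\partial U$ are covered by $o(N)$ cubes of side $\ell$, uniformly in $t$. Subadditivity and averaging over $t$ give
\[
\frac1N\log\Xi_k(U,z)\le\int_{\{y\,:\,y+\ell Q_R\subset U\}}R^{-d}\log\Xi_k(y+\ell Q_R,z)\,dy+o(1).
\]
The integrand is at most $C(z)$. Let $k\to\infty$ and then $R\to\infty$. By \eqref{eq:cubes} and bounded convergence we obtain \eqref{eq:upper}.

\smallskip\noindent\textbf{Lower bound.} Fix $\gamma>0$, and take $\eta$ from the short-range property. Let $Q_R'=[\sqrt R,R-\sqrt R]^d$. Call $y$ \emph{good}, for given $k$ and $R$, if $y+\ell Q_R\subset X$ and
\[
\int_{X\setminus(y+\ell Q_R)}|v_x|^2\le\eta\qquad\text{for all }x\in y+\ell Q_R' .
\]
We claim that a regular point $y$ is good when $R$ is large and $k$ is large in terms of $R$.

For $x=y+\ell u$, the last integral equals
\[
D_k(x)-\int_{Q_R}|K_k(x,y+\ell v)/N|^2\,dv .
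\]
We have $|K_k(x,x')/N|^2=D_k(x)D_k(x')-D_k(x,x')$, so (H2) applies to both terms. If $\rho(y)=0$, the expression tends to $0$. Otherwise it converges, uniformly in $u\in Q_R'$, to
\[
\rho(y)-\rho(y)^2\int_{Q_R}|\K(A_yu,A_yv)|^2dv\ \le\ \rho(y)\int_{|A_y^{-1}w|\ge\sqrt R}|\K(0,w)|^2dw .
\]
Here we used that $|\K(u,v)|$ depends only on $u-v$, and that $\int|\K(0,w)|^2dw=1$. The right-hand side tends to $0$ as $R\to\infty$, which proves the claim.

Apply \eqref{eq:short} to the sets $y+\ell Q_R'\subset y+\ell Q_R$, where $y$ runs over the good points of a tiling. Averaging over $t$ gives
\[
\frac1N\log\Xi_k(X,z)+\gamma\ \ge\ \int_{\{y\text{ good}\}}R^{-d}\log\Xi_k(y+\ell Q_R',e^{-\gamma}z)\,dy .
\]
The integrand is nonnegative. Apply Fatou's lemma as $k\to\infty$, and again as $R\to\infty$. By the claim and \eqref{eq:cubes},
\[
\liminf_{k\to\infty}\frac1N\log\Xi_k(X,z)+\gamma\ge\int_XP(x,e^{-\gamma}z)\,dx .
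\]
The function $p$ is continuous, being finite and convex in $\log z$. Letting $\gamma\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $w_k=N^{-1}\log W_k(\beta)$ and $I(z)=\int_XP(x,z)\,dx-\log z$. By Lemma~\ref{lem:grand}, \eqref{eq:stab} and Stirling's formula,
\[
\limsup_{k\to\infty}w_k\le I(z)-\frac1\beta\le\liminf_{k\to\infty}w_k+\delta(z).
\]
Hence $w_k$ is bounded. Letting $z\to\infty$, we see that $w_k$ converges to a finite limit $w$, and that $I(z)\to w+1/\beta$.

It remains to identify $w$. Put $q(z)=p(z)-\log z$. Since $\int\rho=1$,
\[
I(z)=\int_{\{\rho>0\}}\rho\,q\big(z\rho^{1-1/\beta}\big)\,dx+\Big(1-\frac1\beta\Big)\int_X\rho\log\rho\,dx .
\]
The function $q$ is convex in $\log z$, and $q(z)\geq-\log z$. If it were not nonincreasing, it would be bounded below and tend to $+\infty$ as $z\to\infty$. Fatou's lemma would then give $I(z)\to\infty$, which is false.

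So $q$ decreases to a limit $q_\infty\ge-\infty$. By monotone convergence, the first integral tends to $q_\infty$. It follows that $q_\infty$ is finite, and the theorem holds with $f_\K(\beta)=q_\infty-1/\beta$.
\end{proof}

We also record the distribution of asymptotically maximal configurations.

\begin{lemma}\label{lem:distr}
Let $H_k$ be admissible, $\omega_k$ asymptotically maximal, and $U\subset X$ Jordan measurable. Put $c=f_\K(\infty)$. Then
\[
\frac{|\omega_k\cap U|}N\to\int_U\rho,\qquad
\frac1N\log D_k(\omega_k\cap U)\to J(U):=\int_U\rho\,(c+\log\rho).
\]
\end{lemma}

\begin{proof}
Denote the two sequences by $m_k(U)$ and $e_k(U)$, and let $U'=X\setminus U$. By \eqref{eq:fischer} and Theorem~\ref{thm:general},
\begin{equation}\label{eq:sum}
e_k(U)+e_k(U')\ge J(U)+J(U')-o(1).
\end{equation}
Each term on the left is at most $\log C_0$, so both are bounded. Apply \eqref{eq:upper} with $\beta=\infty$, and use $q(z)\downarrow c$. This gives
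\[
\limsup_{k\to\infty}\big(e_k(U)+m_k(U)\log z\big)\le\log z\int_U\rho+J(U)+o(1),\qquad z\to\infty .
\]
Dividing by $\log z$ shows that $\limsup m_k(U)\le\int_U\rho$. The same holds for $U'$, so $m_k(U)\to\int_U\rho$. The last display now gives $\limsup e_k(U)\le J(U)$, and likewise for $U'$. Together with \eqref{eq:sum}, this proves the lemma.
\end{proof}

\subsection{Verification of the four properties}\label{sec:verify}

We use the following consequence of the definition of $\Xi_k$. For disjoint Borel sets $E_j$, the product $\prod_j\Xi_k(E_j,z)$ is obtained from the formula for $\Xi_k(\bigcup_jE_j,z)$ by replacing $D_k(\omega)$ with $\prod_jD_k(\omega\cap E_j)$.

\medskip\noindent\underline{Monotonicity and subadditivity}. Monotonicity is clear, and the empty configuration gives $\Xi_k\ge1$. Subadditivity follows from \eqref{eq:fischer} and the remark just made.

Suppose next that $m\ge2$ points lie in a cube of side $R\ell$. Divide it into $\lfloor(m/2)^{1/d}\rfloor^d$ equal subcubes, and add the points one at a time using \eqref{eq:step}. At least $m/2$ of them fall in a subcube that already contains a point. By (H1), each of these contributes a factor at most $C_Rm^{-2/d}$, while every point contributes at most $C_0$. After enlarging $C_R$, we get
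\begin{equation}\label{eq:crowd}
D_k(\omega)\le\big(C_R\,m^{-1/d}\big)^m .
\end{equation}
Taking $R=1$ gives the bound $C(z)$.

The same statements hold for $\Xi$, with $\ell=1$. Indeed, $\K$ is the Gram kernel of unit vectors, and the squared distance between two of them, minimized over phases, is $2-2|\K(u,v)|\le 2C|u-v|^2$.

\medskip\noindent\underline{Asymptotics on cubes}. Define
\[
p(z)=\inf_T\frac{\log\Xi(T,z)}{|T|},
\]
where $T$ runs over all nondegenerate parallelepipeds. Given two of them, $T$ and $T'$, the dilate $RT$ is covered by $|RT|/|T'|+O(R^{d-1})$ translates of $T'$. By subadditivity and translation invariance, $\log\Xi(RT,z)/|RT|\to p(z)$ for every $T$. Each $\log\Xi(T,z)$ is convex in $\log z$, and hence so is $p$.

Let $x$ be regular and let $Q$ be a cube. By \eqref{eq:crowd}, configurations with many points contribute negligibly to $\Xi_k(x+\ell Q,z)$, uniformly in $k$. We may therefore pass to the limit for each $m$ separately. If $\rho(x)=0$, the limit is $1$. Otherwise, substitute $x_i=x+\ell u_i$ and then $w_i=A_xu_i$ to obtain
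\[
\Xi_k(x+\ell Q,z)\to\Xi\big(A_xQ,\ z\rho(x)^{1-1/\beta}\big).
\]
Since $|A_xQ|=\rho(x)|Q|$, this proves \eqref{eq:cubes}.

\medskip\noindent\underline{Short-range property}. The proof consists of two inequalities for the regularized determinant $\det(G+\ep I)$. The first says that it nearly factorizes.

\begin{lemma}\label{lem:factor}
Let $Q_j\subset X$ be disjoint Borel sets, and let $\omega=\bigcup_j\omega_j$ with $\omega_j\subset Q_j$. Suppose that $\int_{X\setminus Q_j}|v_x|^2\le\eta$ for all $x\in\omega_j$. Then, for every $\ep>0$,
\[
\prod_jD_k(\omega_j)\le\exp\big(4\sqrt{C_0\eta}\,|\omega|/\ep\big)\,\det\big(G_k(\omega)+\ep I\big).
\]
\end{lemma}

\begin{proof}
Put $m=|\omega|$. Let $T:\C^m\to L^2(X)$ have columns $v_x$, $x\in\omega$, so that $G:=G_k(\omega)=T^*T$. Let $T_0$ have columns $\mathbf 1_{Q_j}v_x$, $x\in\omega_j$. Then $\|T\|_2,\|T_0\|_2\le\sqrt{C_0m}$ and $\|T-T_0\|_2\le\sqrt{\eta m}$. Hence
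\[
\|G-T_0^*T_0\|_1\le2\sqrt{C_0\eta}\,m .
\]
The matrix $T_0^*T_0$ is block diagonal, because the $Q_j$ are disjoint. Let $G_0$ be the block-diagonal part of $G$. Taking the block-diagonal part is an average of unitary conjugations, so it does not increase the trace norm. Therefore $\|G-G_0\|_1\le4\sqrt{C_0\eta}\,m$.

All matrices on the segment from $G_0+\ep I$ to $G+\ep I$ are at least $\ep I$. The derivative of $\log\det$ along this segment is thus at most $\ep^{-1}\|G-G_0\|_1$ in absolute value. It remains to note that $\prod_jD_k(\omega_j)=\det G_0\le\det(G_0+\ep I)$.
\end{proof}

The second inequality says that regularization amounts to deleting points. Let $0<\theta<1$ and $\ep=\theta^2/z$. Expanding in principal minors gives
\begin{equation}\label{eq:minors}
\begin{aligned}
z^{|\omega|}\det\big(G_k(\omega)+\ep I\big)&=\sum_{\omega'\subset\omega}\theta^{2|\omega\setminus\omega'|}z^{|\omega'|}D_k(\omega')\\
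&\le(1+\theta)^{|\omega|}\max_{\omega'\subset\omega}\ \theta^{|\omega\setminus\omega'|}z^{|\omega'|}D_k(\omega').
\end{aligned}
\end{equation}
Choose $\theta$ so that $\log(1+\theta)\le\gamma/2$ and, if $\beta<\infty$, so that $\theta^\beta/\beta\le\gamma$. Then choose $\eta$ so that $4\sqrt{C_0\eta}/\ep\le\gamma/2$. For $\omega\subset\bigcup_jE_j$, Lemma~\ref{lem:factor} and \eqref{eq:minors} give
\[
(e^{-\gamma}z)^{|\omega|}\prod_jD_k(\omega\cap E_j)\le\max_{\omega'\subset\omega}\ \theta^{|\omega\setminus\omega'|}z^{|\omega'|}D_k(\omega').
\]
For $\beta=\infty$, the right-hand side is at most $\Xi_k(X,z)$, and \eqref{eq:short} follows.

For $\beta<\infty$, raise both sides to the power $\beta$ and bound the maximum by the sum. Integrate over configurations with the weights $N^m/m!$, enlarging the domain on the right to $X$. The deleted points contribute the factor $\sum_j(N\theta^\beta)^j/j!$. We obtain
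\[
\prod_j\Xi_k(E_j,e^{-\gamma}z)^\beta\le e^{N\theta^\beta}\,\Xi_k(X,z)^\beta,
\]
which gives \eqref{eq:short}.

\medskip\noindent\underline{Stability}. Let $|\omega|=m<N$ and $D_k(\omega)>0$. Put $r(x)=D_k(\omega\cup\{x\})/D_k(\omega)$, so that $0\le r\le C_0$. Let $e_1,\dots,e_{N-m}$ be an orthonormal basis of the orthogonal complement of $\{v_y:y\in\omega\}$ in $H_k$. By \eqref{eq:step}, $r=N^{-1}\sum_i|e_i|^2$, and hence
\begin{equation}\label{eq:trace}
\int_Xr(x)\,dx=\frac{N-m}N .
\end{equation}

For $\beta=\infty$, let $t_m$ be the supremum of $z^mD_k$ over $m$-point configurations. By \eqref{eq:trace}, $t_{m+1}\ge t_m\,z(N-m)/N$. Therefore
\[
t_{N-j}\le t_N\frac{(N/z)^j}{j!}\le t_Ne^{N/z}.
\]
Since $\Xi_k(X,z)=\max_{m\le N}t_m$ and $t_N=z^NW_k(\infty)$, we get \eqref{eq:stab} with $\delta(z)=1/z$.

For $\beta<\infty$, put $b=\max(\beta,1)$ and $a=\min(1,C_0^{\beta-1})$. Then
\[
\int_Xr^\beta\ge a\Big(\frac{N-m}N\Big)^b .
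\]
This follows from Jensen's inequality if $\beta\ge1$, and from $r^\beta\ge C_0^{\beta-1}r$ if $\beta<1$. Let $t_m$ now be the $m$-th term of the sum defining $\Xi_k(X,z)^\beta$. Since $N/(m+1)\ge1$, we have $t_{m+1}\ge t_m\,az^\beta((N-m)/N)^b$. With $y=N(az^\beta)^{-1/b}$, it follows that
\[
t_N\le\sum_{m\le N}t_m\le t_N\sum_{j\ge0}\Big(\frac{y^j}{j!}\Big)^b\le t_Ne^{by}.
\]
As $t_N=z^{\beta N}(N^N/N!)\,W_k(\beta)^\beta$, this is \eqref{eq:stab} with $\delta(z)=(b/\beta)(az^\beta)^{-1/b}$. \qed

\subsection{Holomorphic sections}\label{sec:holo}

We first explain how a compact $d$-manifold with a smooth positive volume form $\nu$ fits into Section~\ref{sec:general}. Near each point there are coordinates in which $\nu$ is Lebesgue measure; it suffices to integrate its density along the first coordinate. Cover the manifold by finitely many small closed balls in such charts, and make them disjoint by successive subtraction. Translate the images of the resulting pieces so that they are at positive distance from each other. Their union $X$ is Jordan measurable. It is in measure-preserving bijection with the manifold, and the bijection is bi-Lipschitz on each piece.

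For the proof of Theorem~\ref{thm:fluct} we allow the metric to depend on $k$.

\begin{lemma}\label{lem:holo}
Let $h_k\to h$ in $C^\infty$, and give $H_k=H^0(M,L^k)$ the norm defined by $h_k^k$ and $\nu$. Suppose that $k^{-n}B_k\to V\rho$ almost everywhere, with $V$ and $\rho$ associated with $h$ as in Section~4. Then $H_k$ is admissible, with model kernel $\K_{\rm F}$ and density $\rho$.
\end{lemma}

\begin{proof}
Here $d=2n$. Around any $x\in M$, choose holomorphic coordinates $w$ and a holomorphic frame in which $h_k=e^{-\phi_k}$, where $\phi_k$ is a Hermitian form in $w$ plus $O(|w|^3)$. The bounds can be taken uniform in $x$ and $k$. On the ball $|w|\le2k^{-1/2}$, the function $k\phi_k$ is then bounded and has gradient $O(k^{1/2})$.

Let a section of norm one be represented by the holomorphic function $f$. Cauchy's estimates give $|f|\le Ck^{n/2}$ and $|\nabla f|\le Ck^{(n+1)/2}$ on $|w|\le k^{-1/2}$. The same bounds hold for $fe^{-k\phi_k/2}$, which represents the section in a frame of unit length.

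In particular $B_k\le Ck^n$. By dominated convergence, $N/k^n\to V$ and $B_k/N\to\rho$ in $L^1$. The vector $v_x$ represents the functional $s\mapsto N^{-1/2}s(x)$, so the estimates above give (H1) for $|x-y|\le c\ell$. For more distant points, (H1) follows from the bound on $\|v_x\|$.

We turn to (H2). Translation is continuous in $L^1$. Hence, for each $u$, the function $B_k(x+\ell u)/N$ converges to $\rho(x)$ in $L^1$. Every subsequence thus has a further subsequence along which, for almost every interior point $x$,
\begin{equation}\label{eq:diag}
B_k(x+\ell u)/N\to\rho(x)
\end{equation}
for all rational $u$. By (H1), the convergence is then locally uniform in $u\in\R^{d}$. It suffices to prove the convergence in (H2) at such a point $x$. If $\rho(x)=0$, it follows from \eqref{eq:fischer}.

If $\rho(x)>0$, then $\Theta(x)>0$. We may choose $w$ so that $k\phi_k(\zeta/\sqrt k)\to\pi|\zeta|^2$ locally uniformly. In these coordinates $\Theta^n/n!$ agrees with Lebesgue measure at $x$. The point $x+\ell u$ has coordinate $w=\zeta/\sqrt k$, where $\zeta\to A_xu$ and $A_x=V^{-1/(2n)}dw_x$. In particular $|\det A_x|=\rho(x)$.

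Let $F_k(\zeta,\zeta')$ be the kernel $K_k/N$ at $(\zeta/\sqrt k,\zeta'/\sqrt k)$, written in the holomorphic frame. It is holomorphic in $\zeta$ and in $\bar\zeta'$. By \eqref{eq:diag},
\[
F_k(\zeta,\zeta)\to\rho(x)e^{\pi|\zeta|^2}
\]
locally uniformly. By the Cauchy--Schwarz inequality the functions $F_k$ are locally bounded, so they form a normal family. A function holomorphic in $(\zeta,\bar\zeta')$ is determined by its values on the diagonal. Therefore $F_k\to\rho(x)e^{\pi\zeta\cdot\bar\zeta'}$ locally uniformly. In a frame of unit length this says that $K_k/N\to\rho(x)\K_{\rm F}$, and taking determinants gives (H2).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:complex} and~\ref{thm:distr}]
By Theorem~\ref{thm:berman}, Lemma~\ref{lem:holo} applies with $h_k=h$. The statements follow from Theorem~\ref{thm:general} and Lemma~\ref{lem:distr}, with $f_n=f_{\K_{\rm F}}$.
\end{proof}

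\begin{proof}[Proof of Theorem~\ref{thm:fluct}]
Fix $t\in\R$ and consider the metrics $he^{-tu/\sqrt k}$. Put
\[
Z_\beta(t)=\Big\|D_k(\omega)\exp\Big(-t\sqrt k\sum_{x\in\omega}u(x)\Big)\Big\|_{L^\beta(M^N)},
\]
where $D_k$ is defined using $h$. A change of basis multiplies the Vandermonde determinant by a constant. Hence $Z_\beta(t)/Z_1(t)$ is the ratio $W_k(\beta)/W_k(1)$ for the perturbed metric.

By Theorem~\ref{thm:tyz} and Lemma~\ref{lem:holo}, the perturbed sequence is admissible, with the same density $\rho$ for every $t$. Theorem~\ref{thm:general} therefore gives
\begin{equation}\label{eq:compare}
\log\frac{Z_\beta(t)}{Z_\beta(0)}=\log\frac{Z_1(t)}{Z_1(0)}+o(N).
\end{equation}
For $\beta=1$, the intensity of the process is the Bergman measure of the perturbed metric. By Theorem~\ref{thm:tyz}, locally uniformly in $t$,
\[
\begin{aligned}
\frac{d}{dt}\log Z_1(t)&=-k^{n+1/2}\int_Mu\,\frac{(\Theta+tk^{-1/2}dd^cu)^n}{n!}+O(k^{n-1/2})\\
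&=-\sqrt k\,N\int u\,d\mu+tN\sigma^2+O(k^{n-1/2}),
\end{aligned}
\]
where we used $N=Vk^n+O(k^{n-1})$. Integrating in $t$ and applying \eqref{eq:compare}, we find
\[
\log\frac{\|D_k\,e^{-tNY_k}\|_{L^\beta}}{\|D_k\|_{L^\beta}}=\frac{t^2\sigma^2}{2}N+o(N).
\]
For $\beta<\infty$, multiply by $\beta$ and put $s=-\beta t$ to obtain the second claim. For $\beta=\infty$, evaluate the numerator at $\omega_k$. This gives $-tY_k(\omega_k)\le t^2\sigma^2/2+o(1)$ for every $t$. Taking $t$ small and of either sign shows that $Y_k(\omega_k)\to0$.
\end{proof}

\subsection{Eigenfunctions and real polynomials}

\begin{proof}[Proof of Theorem~\ref{thm:riem}]
Take any sequence $\lambda_k\to\infty$, and identify $M$ with a set $X$ as in Section~\ref{sec:holo}. A function $f\in H_\lambda$ of norm one has Sobolev norms $\|f\|_{H^s}\le C_s\lambda^s$. The Gagliardo--Nirenberg inequality gives
\[
\|f\|_\infty\le C\lambda^{d/2},\qquad\|\nabla f\|_\infty\le C\lambda^{d/2+1}.
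\]
By Theorem~\ref{thm:horm}, $N\sim(2\pi)^{-d}\kappa_d\lambda^d$, where $\kappa_d$ is the volume of the unit ball. This proves (H1).

Since $\lambda\ell\to2\pi\kappa_d^{-1/d}$, Theorem~\ref{thm:horm} also gives (H2). Here $\rho=1$, the model kernel is $\K_\Omega$ for the centered ball $\Omega$ of volume one, and $A_x$ is a linear isometry from the metric at $x$ to the Euclidean metric. Theorem~\ref{thm:general} applies, with $g_d=f_{\K_\Omega}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domains}]
Each domain is the quotient of a sphere or a torus by a group $\Gamma$ of coordinate reflections. In each case $\nu$ is the image of the uniform measure, and $H_k$ is the $\Gamma$-invariant part of a larger space $\widetilde H_k$.
\begin{itemize}
\item For the ball, use the map $(y_0,\dots,y_d)\mapsto(y_1,\dots,y_d)$ on the $d$-sphere. The space $\widetilde H_k$ consists of the polynomials of degree at most $k$, and $|\Gamma|=2$.
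\item For the simplex, use $x_i=y_i^2$ on the $d$-sphere. The space $\widetilde H_k$ consists of the polynomials of degree at most $2k$, and $|\Gamma|=2^{d+1}$.
\item For the cube, use $x_i=\cos\theta_i$ on the torus. The space $\widetilde H_k$ is spanned by the functions $e^{i\langle m,\theta\rangle}$ with $\sum_i|m_i|\le k$, and $|\Gamma|=2^d$.
\end{itemize}
Counting dimensions gives $\widetilde N/N\to|\Gamma|$ in all three cases.

The sequences $\widetilde H_k$ are admissible with $\rho=1$, and $\widetilde K_k/\widetilde N\to0$ uniformly on compact sets off the diagonal. For the sphere this follows from the preceding proof and Theorem~\ref{thm:horm}. For the torus,
\[
\widetilde K_k(\theta,\theta')/\widetilde N=\widetilde N^{-1}\sum_m e^{i\langle m,\theta-\theta'\rangle}.
\]
Condition (H1) is immediate. At the scale $\widetilde N^{-1/d}$ this expression is a Riemann sum for $\K_\Omega$, where $\Omega$ is the cross-polytope of volume one, and this gives (H2). Away from the diagonal it is $O(1/k)$, as one sees by summing a geometric series in one coordinate.

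Identify the domain with the closed hemisphere, the closed spherical orthant, or $[0,\pi]^d$, respectively, with the uniform measure normalized to one. The vector $v_x$ equals $(\widetilde N/N)^{1/2}$ times the orthogonal projection of $\widetilde v_x$ onto $H_k$, so (H1) is inherited. Moreover,
\[
\frac{K_k(x,y)}N=\frac{\widetilde N}{|\Gamma|N}\sum_{g\in\Gamma}\frac{\widetilde K_k(x,gy)}{\widetilde N}.
\]
When $x$ and $y$ approach an interior point of the fundamental domain, the terms with $g\ne1$ tend to zero. The microscopic scales of the two sequences agree asymptotically, because the measure is multiplied by $|\Gamma|$ and the dimension is asymptotically divided by $|\Gamma|$. Thus (H2) is inherited as well, with $\rho=1$ and the same model kernel. Theorem~\ref{thm:general} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ARVW} A. Anderson, A. Reznikov, O. Vlasiuk, E. White, Polarization and covering on sets of low smoothness, arXiv preprint, June 2021.

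\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, \emph{Adv. Theor. Math. Phys.} 23 (2019).

\bibitem{Ber} R. Berman, Bergman kernels and equilibrium measures for line bundles over projective manifolds, \emph{Amer. J. Math.} 131 (2009).

\bibitem{BerLDP} R. Berman, Determinantal point processes and fermions on complex manifolds: large deviations and bosonization, \emph{Comm. Math. Phys.} 327 (2014).

\bibitem{BerU} R. Berman, Determinantal point processes and fermions on polarized complex manifolds: bulk universality, in \emph{Algebraic and Analytic Microlocal Analysis}, Springer, 2018.

\bibitem{BB} R. Berman, S. Boucksom, Growth of balls of holomorphic sections and energy at equilibrium, \emph{Invent. Math.} 181 (2010).

\bibitem{BBW} R. Berman, S. Boucksom, D. Witt Nystr\"om, Fekete points and convergence towards equilibrium measures on complex manifolds, \emph{Acta Math.} 207 (2011).

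\bibitem{BS} L. B\'etermin, E. Sandier, Renormalized energy and asymptotic expansion of optimal logarithmic energy on the sphere, \emph{Constr. Approx.} 47 (2018).

\bibitem{BHS} J. Brauchart, D. Hardin, E. Saff, The next-order term for optimal Riesz and logarithmic energy asymptotics on the sphere, \emph{Contemp. Math.} 578 (2012).

\bibitem{CMMO} T. Carroll, J. Marzo, X. Massaneda, J. Ortega-Cerd\`a, Equidistribution and $\beta$-ensembles, \emph{Ann. Fac. Sci. Toulouse Math.} 27 (2018).

\bibitem{DMN} T.-C. Dinh, X. Ma, V.-A. Nguy\^en, Equidistribution speed for Fekete points associated with an ample line bundle, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017).

\bibitem{DN} T.-C. Dinh, V.-A. Nguy\^en, Large deviation principle for some beta ensembles, \emph{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem{Fek} M. Fekete, \"Uber die Verteilung der Wurzeln bei gewissen algebraischen Gleichungen mit ganzzahligen Koeffizienten, \emph{Math. Z.} 17 (1923).

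\bibitem{GY} H.-O. Georgii, H. J. Yoo, Conditional intensity and Gibbsianness of determinantal point processes, \emph{J. Stat. Phys.} 118 (2005).

\bibitem{HSV} D. Hardin, E. Saff, O. Vlasiuk, Asymptotic properties of short-range interaction functionals, arXiv preprint.

\bibitem{Hor} L. H\"ormander, The spectral function of an elliptic operator, \emph{Acta Math.} 121 (1968).

\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres, B. Vir\'ag, Determinantal processes and independence, \emph{Probab. Surv.} 3 (2006).

\bibitem{LS} T. Lebl\'e, S. Serfaty, Large deviation principle for empirical fields of Log and Riesz gases, \emph{Invent. Math.} 210 (2017).

\bibitem{LO} N. Lev, J. Ortega-Cerd\`a, Equidistribution estimates for Fekete points on complex manifolds, \emph{J. Eur. Math. Soc.} 18 (2016).

\bibitem{MM} X. Ma, G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Birkh\"auser, 2007.

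\bibitem{MO} J. Marzo, J. Ortega-Cerd\`a, Equidistribution of Fekete points on the sphere, \emph{Constr. Approx.} 32 (2010).

\bibitem{OAI} OpenAI, Triangular minimality for planar Coulomb renormalized energy, preprint, September 2026, github.com/openai/math.

\bibitem{RSZ} E. Rakhmanov, E. Saff, Y. Zhou, Minimal discrete energy on the sphere, \emph{Math. Res. Lett.} 1 (1994).

\bibitem{Rue} D. Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.

\bibitem{SS} E. Sandier, S. Serfaty, 2D Coulomb gases and the renormalized energy, \emph{Ann. Probab.} 43 (2015).

\bibitem{SW} I. Sloan, R. Womersley, Extremal systems of points and numerical integration on the sphere, \emph{Adv. Comput. Math.} 21 (2004).

\end{thebibliography}

\end{document}
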